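\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage[numbers,square]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxed]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\alg}{\mathrm{ALG}}
\newcommand{\opt}{\mathrm{OPT}}

\title{The Optimal Competitive Ratio of Online Matching with Stochastic Rewards and Equal Probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In online matching with stochastic rewards, introduced by Mehta and Panigrahi (FOCS 2012), a match succeeds only with a given probability, and algorithms are compared with a linear programming benchmark.
We determine the optimal competitive ratio in the case they studied, where all success probabilities are equal. It is
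\[
    1 - \Big(1 - \frac1e\Big) \exp\Big(-\frac{e-2}{e-1}\Big) \approx 0.5838 ~.
\]
The best previous bounds were $0.576$, for vanishing probabilities only, and $0.594$.
The optimal algorithm is a variant of Ranking in which the rank of a vertex expires after about $1/p$ failed matches, where $p$ is the success probability.
Its guarantee holds for every $p$, with vertex weights, and even when the probability varies from one offline vertex to another.
It also extends to vanishing probabilities of product form.
We further show that neither Ranking nor Stochastic Balance, the two algorithms studied so far in this setting, attains the optimal ratio.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

An advertising platform knows its advertisers in advance, but it must assign each impression at the moment the impression appears.
Online bipartite matching is the basic model of this task.
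The advertisers are the offline vertices of a bipartite graph, and the impressions are online vertices that arrive one at a time.
\citet{KVV90} settled the model in the paper that introduced it.
Their Ranking algorithm draws a random order of the offline vertices and gives each arrival to its first available neighbor.
It is $(1-\frac1e)$-competitive, and no algorithm does better.

\paragraph{Online Matching with Stochastic Rewards.}
An advertiser usually pays only for a click.
\citet{MP12} therefore attach a success probability to each edge.
After a failed match the offline vertex stays available, but the online vertex is lost.
The goal is to maximize the expected number of offline vertices with a successful match, and the benchmark is the natural linear program (LP).

\citet{MP12} concentrate on \emph{equal probabilities}, where every edge succeeds with the same probability $p$.
They prove that Ranking is $0.534$-competitive.
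They also prove that Stochastic Balance, which picks the available neighbor with the fewest failed matches, is $0.567$-competitive as $p \to 0$.
On the negative side, no algorithm is better than $0.621$-competitive, so the answer is not the familiar $1-\frac1e$.
The hardness bound has since been lowered to $0.597$ by \citet{ZSZJD24} and to $0.594$ by \citet{DiMa25}, using instances found by machine learning.

\paragraph{Randomized Online Primal Dual.}
Progress on the algorithmic side has come from the framework of \citet{DJK13}, which splits the gain of each match between its two endpoints.
\citet{HZ20} made the framework work for stochastic rewards by accounting for an offline vertex together with a whole set of its neighbors, as in the configuration LP.
For vanishing probabilities they obtain $0.576$ in the equal case, through Stochastic Balance, and $0.572$ in the unequal case.
\citet{HJSSWZ23} use the same LP to show that Ranking is $0.572$-competitive for all equal probabilities.
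The optimal ratio has remained open even for equal and vanishing probabilities.

\subsection{Our Contributions}
\label{sec:contributions}

We close the gap for equal probabilities. Throughout the paper, let
\[
    \Gamma = 1 - \Big(1 - \frac1e\Big) \exp\Big(-\frac{e-2}{e-1}\Big) = 0.58384\ldots
\]

\begin{theorem}
    \label{thm:algorithm}
    There is a $\Gamma$-competitive randomized algorithm for vertex-weighted online matching with stochastic rewards with equal probabilities.
    More generally, the guarantee holds whenever the success probability $p_{uv} = p_u \in (0,1]$ depends only on the offline vertex $u$.
\end{theorem}

\begin{theorem}
    \label{thm:hardness}
    For every $p \in (0,1]$, no randomized online algorithm has a competitive ratio greater than $\Gamma + p$ on unweighted instances in which all success probabilities equal $p$.
\end{theorem}

Hence the optimal ratio for equal probabilities is exactly $\Gamma$, both in the worst case over $p$ and in the limit $p \to 0$, with or without vertex weights.
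Table~\ref{tab:summary} compares this with earlier bounds.

\begin{table}[t]
    \centering
    \renewcommand{\arraystretch}{1.2}
    \begin{tabular}{|c|c|c|c|}
        \hline
        & Equal & Vanishing Equal & Vanishing Decomposable \\
        \hline
        Best Previous Algorithm & $0.572$~\cite{HJSSWZ23} & $0.576$~\cite{HZ20} & $0.572$~\cite{HZ20} \\
        \hline
        \textbf{Optimal Ratio (This Paper)} & \multicolumn{3}{c|}{$\Gamma \approx \mathbf{0.5838}$} \\
        \hline
        Best Previous Hardness & \multicolumn{3}{c|}{$0.594$~\cite{DiMa25}} \\
        \hline
    \end{tabular}
    \caption{Competitive ratios against the LP benchmark, by type of success probabilities}
    \label{tab:summary}
\end{table}

\paragraph{Where the Constant Comes From.}
The following discussion is informal.
Suppose that an offline vertex which has already succeeded with probability $x$ keeps a share $g(x)$ of its next gain, and offers $1-g(x)$ to the online vertex.
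Fix an offline vertex $u$, and let $S$ be the $1/p$ online vertices that the LP assigns to it.
Suppose other arrivals have brought $u$ to level $x$, so that it has collected $\int_0^x g$.
There are two extreme continuations.
In the first, $S$ is served by other offline vertices at the same level, and collects $1-g(x)$.
In the second, $S$ has no neighbor but $u$, which yields a further $(1-\frac1e)(1-x)$.
So we would like to have, for all $x$,
\[
    \int_0^x g(z)\,dz + \min\Big\{ 1-g(x),\ \Big(1-\frac1e\Big)(1-x) \Big\} \ge \Gamma ~.
\]
The best solution is an exponential that stops growing at $1-\frac1e$, and it gives our value of $\Gamma$.
The instance behind Theorem~\ref{thm:hardness} consists of these two scenarios.

\paragraph{Expiring Ranks.}
The difficulty is to lose nothing in any other scenario.
Stochastic Balance loses when part of $S$ is matched to $u$ first.
This raises the load of $u$, and the rest of $S$ can then be drawn away by poor offers.
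Ranking loses when $u$ is untouched until $S$ arrives.
A good rank then yields a success only with probability $1-\frac1e$, and a bad rank yields nothing.

\begin{theorem}
    \label{thm:suboptimal}
    There are unweighted instances with arbitrarily small equal probabilities on which Ranking obtains less than $0.578$ of the benchmark, and others on which Stochastic Balance obtains less than $0.5834$ of it.
    Both numbers are smaller than $\Gamma$.
\end{theorem}

Our algorithm takes one feature from each.
About two thirds of the offline vertices are \emph{promoted} at random, and their offers are set by random ranks, as in Ranking.
A rank \emph{expires} after about $1/p$ failed matches, so offers fall with load, as in Stochastic Balance.
A vertex whose rank has expired, or that was never promoted, offers the flat share $\frac1e$.

The analysis uses the alternating path argument of \citet{HZ20}, in which an offline vertex is replaced by one copy for each match that it can receive.

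\begin{itemize}
    \item \textbf{(Informal) Structural Lemma:~} Adding one copy hurts no online vertex, and for each level it lifts the share of at most one online vertex across that level.
\end{itemize}

We apply it in two directions.
Above level $\frac1e$, we compare with the run from which $u$ is absent.
This shows that a promoted $u$ is matched often enough to pay for $S$.
At level $\frac1e$, we compare with the run in which $u$ never succeeds.
This limits the harm that an early success of $u$ does to $S$.
The promoted outcomes fall slightly short in the second comparison and the unpromoted ones have a surplus.
An inequality in one variable shows that the surplus always suffices.
No part of the proof needs a computer.

\paragraph{Unequal Probabilities.}
The same ratio is optimal for vanishing \emph{decomposable} probabilities, which are products of an offline factor and an online factor.

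\begin{theorem}
    \label{thm:decomposable}
    Suppose that $p_{uv} = p_u r_v$, where the factors $p_u \in (0,p]$ and $r_v \in (0,1]$ are revealed to the algorithm and $p \le 1$.
    Then there is a $(1-\sqrt{p}/2)\,\Gamma$-competitive algorithm for the vertex-weighted problem.
\end{theorem}

We do not settle general unequal probabilities, for which the structural lemma fails~\cite{HZ20}.
In the vanishing case, Theorem~\ref{thm:hardness} and \cite{HZ20} place the optimal ratio between $0.572$ and $\Gamma$.

\subsection{Related Works}
\label{sec:related-works}

The surveys of \citet{Mehta13} and \citet{HTW24} cover online matching broadly.
\citet{AGKM11} extend Ranking to vertex weights by perturbing the weights with an exponential function, and our offers have this form.
\citet{KP00} and \citet{MSVV07} develop load balancing for large capacities.
\citet{HTWZ20} combine Ranking with load balancing in a different way for fully online matching.
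The cap of $1-\frac1e$ on the offline share already appears in \cite{HZ20}, and \citet{HJSSWZ23} also study a whole neighborhood of $u$ under Ranking.
\citet{Udwani26} mixes greedy offers with ranked ones, using offers that do not change over time.
To our knowledge, ranks that expire are new.

\citet{MWZ15} were the first to beat $\frac12$ for vanishing unequal probabilities.
For offline vertices of large capacity, the optimal ratio tends to $1-\frac1e$~\cite{GNR14,AS24}.

Another line of work replaces the LP by a weaker benchmark, the best offline policy that does not know the outcomes in advance.
Against it, \citet{GU23} obtain the optimal ratio $1-\frac1e$ for decomposable probabilities, and \citet{Udwani24} reduces this result to deterministic rewards.
We use the coupling from the latter paper for Theorem~\ref{thm:decomposable}.
Recently, \citet{Udwani26} beat $\frac12$ against offline policies for arbitrary probabilities.
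These guarantees do not carry over to the LP benchmark.

\section{Preliminaries}
\label{sec:preliminaries}

We write $z^+ = \max\{z,0\}$ and use the convention $0^0 = 1$.

\subsection{Model}
\label{sec:model}

An instance is a bipartite graph $(U \cup V, E)$ with a weight $w_u > 0$ for each $u \in U$, a probability $p_{uv} \in (0,1]$ for each edge, and an arrival order of $V$.
It is fixed before the algorithm starts.
The algorithm initially knows $U$ and the weights, and it learns the edges of $v \in V$ and their probabilities when $v$ arrives.
It may then \emph{match} $v$ to one unsuccessful neighbor $u$.
With probability $p_{uv}$, independently of everything else, $u$ becomes \emph{successful}, and the algorithm sees the outcome.
Let $\alg$ be the total weight of the successful vertices at the end, and let $N_u$ be the set of neighbors of $u$.

\paragraph{Alternative Viewpoint.}
Suppose $p_{uv} = p_u$ for all edges.
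Following \citet{MP12}, we draw the outcomes in advance.
Each $u$ has an independent hidden \emph{threshold} $\theta_u \in \{1,2,\dots\}$ with
\[
    \Pr[\theta_u \ge j] = (1-p_u)^{j-1} ~,
\]
and it succeeds on its $\theta_u$-th match.
This description is exact for every value of $p_u$.
Each match of $u$ succeeds with probability $p_u$, and at most one of them succeeds, so
\begin{equation}
    \label{eqn:load}
    \E[\alg] = \sum_{u \in U} w_u p_u \, \E[\text{number of matches of } u] ~.
\end{equation}

\paragraph{Benchmark.}
As in \cite{MP12,HZ20}, $\opt$ is the optimal value of the following LP:
\begin{align*}
    \textbf{StdLP:} \qquad \textrm{maximize} \quad & \textstyle \sum_{(u,v) \in E} w_u p_{uv} x_{uv} \\
    \textrm{subject to} \quad & \textstyle \sum_{v \in N_u} p_{uv} x_{uv} \le 1 && \forall u \in U \\
    & \textstyle \sum_{u : (u,v) \in E} x_{uv} \le 1 && \forall v \in V \\
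    & x_{uv} \ge 0 && \forall (u,v) \in E
\end{align*}
An algorithm is $\gamma$-competitive on a class of instances if $\E[\alg] \ge \gamma \cdot \opt$ on each of them.

\subsection{Randomized Online Primal Dual}
\label{sec:primal-dual}

A \emph{fractional configuration} of $u$ is a vector $y \in [0,1]^{N_u}$ with $\sum_{v \in N_u} p_{uv} y_v \le 1$.
The next lemma is the condition of \citet{HZ20} with fractional configurations in place of sets.
This change lets us compare with StdLP even when the probabilities are large.

\begin{lemma}
    \label{lem:primal-dual}
    An algorithm is $\Gamma$-competitive if there are nonnegative random variables $\alpha_u$ and $\beta_v$ with the following properties.
    \begin{enumerate}
        \item \emph{Equal objectives:} $\E\big[\sum_{u \in U} \alpha_u + \sum_{v \in V} \beta_v\big] = \E[\alg]$.
        \item \emph{Approximate dual feasibility:} For every $u \in U$ and every fractional configuration $y$ of $u$,
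        \[
            \E\Big[\alpha_u + \sum_{v \in N_u} y_v \beta_v\Big] \ge \Gamma \cdot w_u \sum_{v \in N_u} p_{uv} y_v ~.
        \]
    \end{enumerate}
\end{lemma}

\begin{proof}
    Let $x$ be an optimal solution of StdLP.
    Apply the second property to each $u$ with $y_v = x_{uv}$, and sum over $u$.
    The right side is $\Gamma \cdot \opt$.
    The left side is at most $\E[\alg]$, because $\sum_u x_{uv} \le 1$ and $\beta_v \ge 0$.
\end{proof}

\section{Equal Probabilities}
\label{sec:equal}

This section proves Theorem~\ref{thm:algorithm}, so we assume that $p_{uv} = p_u$.
Define
\[
    b = \frac1e ~, \qquad c = 1 - \frac1e ~, \qquad \lambda = \frac{e-2}{e-1} \approx 0.418 ~, \qquad g(\rho) = c\, e^{\rho - \lambda} \quad (0 \le \rho \le \lambda) ~.
\]
As $\rho$ goes from $0$ to $\lambda$, the value $1-g(\rho)$ decreases from $\Gamma$ to $b$.
Direct calculation gives
\begin{equation}
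    \label{eqn:constants}
    c(1-\lambda) = b ~, \qquad \frac{\lambda}{c} = \frac{1-2b}{c^2} ~, \qquad 1 - \frac{\lambda}{c} = \frac{b^2}{c^2} ~.
\end{equation}

\subsection{Algorithm}
\label{sec:algorithm}

Each offline vertex $u$ draws two independent random variables.
Its \emph{rank} $\rho_u$ is uniform on $[0,c]$, and $u$ is \emph{promoted} if $\rho_u < \lambda$.
Its \emph{lifetime} $L_u$ is the number of matches for which the rank is valid.

We choose the lifetime so that $L_u$ matches contain a success with probability exactly $c$.
Let $q = 1-p_u$, and let $m \ge 1$ be the least integer with $q^m \le b$.
Set $L_u = m$ with probability $(q^{m-1}-b)/(q^{m-1}-q^m)$, and $L_u = m-1$ otherwise.
For small $p_u$ this is about $1/p_u$.
For every integer $j \ge 0$ we have
\begin{equation}
    \label{eqn:lifetime}
    \E\big[q^{L_u}\big] = b ~, \qquad \E\big[1 - q^{\min\{L_u,\, j\}}\big] = \min\{1-q^j,\ c\} ~.
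\end{equation}
The first identity is the choice of the probability.
For the second, $\min\{L_u,j\} = j$ and $1-q^j < c$ when $j \le m-1$, while $\min\{L_u,j\} = L_u$ and $1-q^j \ge c$ when $j \ge m$.

The \emph{offer} of $u$ for its $j$-th match is
\[
    o_u(j) = \begin{cases}
        1 - g(\rho_u) & \text{if $u$ is promoted and $j \le L_u$,} \\
        b & \text{otherwise.}
    \end{cases}
\]
Offers are non-increasing in $j$ and are never below $b$.

\begin{algorithm}[h]
    \caption{Expiring Ranking}
    \label{alg:expiring}
    draw $\rho_u$ and $L_u$ independently for each $u \in U$\;
    \For{each online vertex $v \in V$}{
        for each unsuccessful neighbor $u$, let $j_u$ be its number of matches so far\;
        match $v$ to the unsuccessful neighbor, if any, with the largest $w_u p_u \, o_u(j_u+1)$, breaking ties by a fixed order of $U$\;
    }
\end{algorithm}

The algorithm need not know $p_u$ in advance, since it can draw $L_u$ when the first edge of $u$ appears.

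\subsection{Dual Assignment}
\label{sec:dual}

All dual variables start at $0$. When $v$ becomes the $j$-th match of $u$:
\begin{enumerate}
    \item Set $\beta_v = w_u p_u \, o_u(j)$.
    \item Increase $\alpha_u$ by $w_u p_u \big(1 - o_u(j)\big)$.
\end{enumerate}
Each match of $u$ adds $w_u p_u$ in total, so the first property of Lemma~\ref{lem:primal-dual} follows from Eqn.~\eqref{eqn:load}.

\subsection{Randomized Primal Dual Analysis}
\label{sec:analysis}

Fix an offline vertex $u$ and a fractional configuration $y$ of $u$.
Scale all weights so that $w_u = 1$.
Fix the ranks, lifetimes and thresholds of all other offline vertices.
We prove approximate dual feasibility over the randomness of $\rho_u$, $L_u$ and $\theta_u$ alone.
We write these as $\rho$, $L$ and $\theta$, and we write $p = p_u$ and $q = 1-p$.

The \emph{quality} of an online vertex $v$ is $\beta_v/p$, which is $0$ if $v$ is unmatched.
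The \emph{mass} of $v \in N_u$ is $p y_v$.
Each mass is at most $p$, and the masses sum to at most $1$.
We compare the actual run with two others.

\begin{itemize}
    \item \textbf{The run without $u$.~}
    Let $\tau_v$ be the quality of $v$ when $u$ is deleted from the graph.
    For $a > 0$, let $n(a)$ be the number of vertices $v \in N_u$ with $\tau_v < a$, and let $s(a)$ be their total mass.
    Put $\sigma = s(b)$.
    None of these quantities depends on $\rho$, $L$ or $\theta$, and
    \begin{equation}
        \label{eqn:mass}
        s(a) \le \min\{1,\ p \cdot n(a)\} ~.
    \end{equation}
    \item \textbf{The run in which $u$ never succeeds.~}
    Let $\ell$ be the number of matches of $u$ when $\theta = \infty$.
    It depends on $\rho$ and $L$ but not on $\theta$.
\end{itemize}

The next lemma contains all that we need about the matching. We prove it in Section~\ref{sec:structural}.

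\begin{lemma}
    \label{lem:structural}
    For all $\rho$, $L$ and $\theta$, the following hold.
    \begin{enumerate}
        \item[(a)] Vertex $u$ is matched exactly $\min\{\theta, \ell\}$ times.
        \item[(b)] Every online vertex $v$ has quality at least $\tau_v$.
        \item[(c)] We have $\ell \ge n(b)$. If $u$ is promoted, then also $\ell \ge \min\{L,\ n(1-g(\rho))\}$.
        \item[(d)] At most $(\ell-\theta)^+$ neighbors of $u$ have quality less than $b$.
    \end{enumerate}
\end{lemma}

\paragraph{Contribution from $\alpha_u$.}
The offline share is determined by $\ell$.

\begin{lemma}
    \label{lem:alpha}
    Fix $\rho$ and $L$. Let $k = \min\{\ell, L\}$. Then
    \[
        \E_\theta[\alpha_u] = \begin{cases}
            g(\rho)\,(1-q^k) + c\,(q^k - q^\ell) & \text{if $u$ is promoted,} \\
            c\,(1-q^\ell) & \text{otherwise.}
        \end{cases}
    \]
\end{lemma}

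\begin{proof}
    By Lemma~\ref{lem:structural}(a), the $j$-th match of $u$ takes place exactly when $j \le \ell$ and $\theta \ge j$.
    Hence $\E_\theta[\alpha_u] = \sum_{j=1}^{\ell} p q^{j-1} (1-o_u(j))$.
    Summing the geometric series gives the claim.
\end{proof}

\paragraph{Contribution from $\beta_v$'s.}
Neighbors with $\tau_v \ge b$ keep at least their quality from the run without $u$.
Part of the remaining mass $\sigma$ is lifted to quality $b$ by the presence of $u$.

\begin{lemma}
    \label{lem:beta}
    Fix $\rho$ and $L$. Then
    \[
        \E_\theta\Big[\sum_{v \in N_u} y_v \beta_v\Big] \ge \sum_{v \in N_u : \tau_v \ge b} p y_v \tau_v + b\,(e^\sigma - 1)\, q^\ell ~.
    \]
\end{lemma}

\begin{proof}
    The first term follows from Lemma~\ref{lem:structural}(b).
    The neighbors with $\tau_v < b$ have mass $\sigma$.
    By Lemma~\ref{lem:structural}(d), at most $p(\ell-\theta)^+$ of this mass has quality less than $b$.
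    So these neighbors contribute at least $b$ times
    \[
        \E_\theta\Big[\big(\sigma - p(\ell-\theta)^+\big)^+\Big] = \int_0^\sigma \Pr\big[p(\ell-\theta)^+ \le t\big]\,dt ~.
    \]
    Fix $t \in [0,\sigma)$ and let $i = \lfloor t/p \rfloor + 1$.
    By Eqn.~\eqref{eqn:mass} and Lemma~\ref{lem:structural}(c) we have $\sigma \le p\ell$, so $1 \le i \le \ell$.
    The event in the integral is $\theta \ge \ell - i + 1$, which has probability $q^{\ell-i}$.
    Since $q \le e^{-p}$ and $p \cdot i > t$,
    \[
        q^{\ell-i} \ge q^\ell e^{p \cdot i} \ge q^\ell e^t ~.
    \]
    Integrating over $t$ gives $q^\ell(e^\sigma-1)$.
\end{proof}

\paragraph{Combining the Contributions.}
The first term in Lemma~\ref{lem:beta} does not depend on $\rho$ or $L$.
We collect the other terms in
\[
    \Phi(\rho, L) = \E_\theta[\alpha_u] + \kappa\, q^\ell ~, \qquad \text{where } \kappa = b\,(e^\sigma-1) ~.
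\]
Since $\sigma \le 1$, we have $\kappa \le b(e-1) = c$.
In words, the flat share $c$ that $u$ earns from a further match covers the further harm that this match can do to its neighbors.

\begin{lemma}
    \label{lem:combined}
    If $u$ is not promoted, then $\Phi(\rho,L) \ge 1 - e^{-\sigma}$.
    If $u$ is promoted, then
    \[
        \E_L\big[\Phi(\rho,L)\big] \ge c\, g(\rho)\, s\big(1-g(\rho)\big) + b^2 (e^\sigma - 1) ~.
    \]
\end{lemma}

\begin{proof}
    Suppose $u$ is not promoted.
    From $\sigma \le p\ell$ we get $q^\ell \le e^{-\sigma}$.
    Lemma~\ref{lem:alpha} and $\kappa \le c$ give
    \[
        \Phi(\rho,L) = c - (c-\kappa)\, q^\ell \ge c - (c-\kappa)\, e^{-\sigma} = (c+b)(1-e^{-\sigma}) = 1 - e^{-\sigma} ~.
    \]

    Suppose $u$ is promoted, and let $a = 1-g(\rho)$ and $k = \min\{\ell,L\}$.
    By Lemma~\ref{lem:structural}(c) we have $\min\{L, n(a)\} \le k \le L$. Therefore
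    \begin{align*}
        \Phi(\rho,L)
        &= g(\rho)(1-q^k) + c\,(q^k - q^\ell) + \kappa\, q^\ell && \text{(Lemma~\ref{lem:alpha})} \\
        &\ge g(\rho)(1-q^k) + \kappa\, q^k && \text{($\kappa \le c$ and $k \le \ell$)} \\
        &\ge g(\rho)\big(1-q^{\min\{L,\, n(a)\}}\big) + \kappa\, q^L ~.
    \end{align*}
    The number $n(a)$ does not depend on $L$, so Eqn.~\eqref{eqn:lifetime} gives
    \[
        \E_L\big[\Phi(\rho,L)\big] \ge g(\rho) \min\{1-q^{n(a)},\ c\} + \kappa b ~.
    \]
    Finally, Eqn.~\eqref{eqn:mass} and the concavity of $1-e^{-z}$ on $[0,1]$ give $1-q^{n(a)} \ge 1-e^{-s(a)} \ge c\, s(a)$.
    Also $c \ge c\, s(a)$, so the minimum is at least $c\, s(a)$.
\end{proof}

The last ingredient is an elementary inequality, which we verify in Section~\ref{sec:inequality}.

\begin{lemma}
    \label{lem:inequality}
    For every $\sigma \in [0,1]$,
    \[
        \frac{\lambda}{c} \cdot b^2 (e^\sigma - 1) + \Big(1 - \frac{\lambda}{c}\Big)(1 - e^{-\sigma}) \ge b\,\sigma ~.
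    \]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:algorithm}]
    The rank $\rho$ has density $1/c$ on $[0,c]$, and $u$ is promoted with probability $\lambda/c$.
    Averaging Lemma~\ref{lem:combined} over $\rho$ and applying Lemma~\ref{lem:inequality}, we get
    \[
        \E_{\rho,L}\big[\Phi(\rho,L)\big] \ge \int_0^\lambda g(\rho)\, s\big(1-g(\rho)\big)\,d\rho + b\,\sigma ~.
    \]
    Since $g' = g$, the substitution $a = 1-g(\rho)$ turns the integral into
    \[
        \int_b^\Gamma s(a)\,da = \sum_{v \in N_u} p y_v \big(\Gamma - \max\{\tau_v, b\}\big)^+ ~.
    \]
    The term $b\sigma$ and the first term of Lemma~\ref{lem:beta} add up to $\sum_{v \in N_u} p y_v \max\{\tau_v,b\}$.
    Hence
    \[
        \E\Big[\alpha_u + \sum_{v \in N_u} y_v \beta_v\Big]
        \ge \sum_{v \in N_u} p y_v \Big( \max\{\tau_v,b\} + \big(\Gamma - \max\{\tau_v,b\}\big)^+ \Big)
        \ge \Gamma \sum_{v \in N_u} p y_v ~.
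    \]
    This holds for every realization of the randomness of the other offline vertices.
    So approximate dual feasibility holds, and Lemma~\ref{lem:primal-dual} completes the proof.
\end{proof}

\subsection{Structural Lemma}
\label{sec:structural}

We use the representation by copies from \citet{HZ20}.
Fix all ranks, lifetimes and thresholds.
Replace each offline vertex $u'$ by copies $(u',1), \dots, (u',\theta_{u'})$ with the same neighbors as $u'$.
Give copy $(u',j)$ the \emph{price} $w_{u'} p_{u'} o_{u'}(j)$.
Order the copies by decreasing price, breaking ties first by the fixed order of $U$ and then by increasing $j$.

Offers are non-increasing, so $(u',j)$ precedes $(u',j+1)$.
Moreover, $u'$ is unsuccessful exactly as long as one of its copies is unused.
Algorithm~\ref{alg:expiring} is therefore the greedy process in which each online vertex takes its first unused adjacent copy.
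The variable $\beta_v$ is the price of the copy that $v$ takes, or $0$ if it takes none.

The following lemma is essentially the alternating path lemma of \cite{HZ20}. We include a proof.

\begin{lemma}
    \label{lem:one-copy}
    Run the greedy process on two sets of copies, the larger of which has one more copy.
    Let $\beta_v$ and $\beta'_v$ be the prices that $v$ obtains in the smaller and the larger system.
    Then $\beta'_v \ge \beta_v$ for all $v$.
    For each $a > 0$, at most one $v$ satisfies $\beta_v < a \le \beta'_v$.
\end{lemma}

\begin{proof}
    We claim that at all times the unused copies of the larger system are those of the smaller system together with at most one \emph{extra} copy.
    This holds initially.
    If an arrival does not take the extra copy in the larger system, then it acts identically in both systems.
    Suppose it takes the extra copy $z$.
    If it takes a copy $z'$ in the smaller system, then $z'$ comes after $z$ in the order and becomes the new extra copy.
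    If it takes nothing there, then the two systems agree from then on.
    This proves the claim.

    It follows that the prices $\pi_1 \ge \pi_2 \ge \cdots$ of the successive extra copies are non-increasing.
    The $i$-th arrival on which the systems differ has $\beta'_v = \pi_i$ and $\beta_v = \pi_{i+1}$, where $\pi_{i+1} = 0$ if the extra copy disappears.
    The intervals $(\pi_{i+1}, \pi_i]$ are disjoint, so at most one of them contains $a$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structural}]
    For $j \in \{0,1,\dots,\infty\}$, let \emph{run $j$} be the greedy process in which only the first $j$ copies of $u$ are present.
    Run $0$ defines the values $\tau_v$, run $\theta$ is the actual run, and run $\infty$ uses exactly the first $\ell$ copies of $u$.

    Deleting copies that are never taken changes no decision, so run $j$ equals run $\infty$ for $j \ge \ell$.
    For $j < \ell$, the two runs agree until run $\infty$ takes $(u,j+1)$, and by then the first $j$ copies have been taken.
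    This proves (a).
    Applying Lemma~\ref{lem:one-copy} to consecutive runs from run $0$ to run $\theta$ proves (b).

    The copy $(u,\ell+1)$ stays unused throughout run $\infty$.
    So in run $\ell$, which is the same run, every neighbor of $u$ has quality at least $o_u(\ell+1)$.

    Let $0 < a \le o_u(\ell+1)$.
    Then $n(a)$ neighbors of $u$ have quality less than $a$ in run $0$, and none does in run $\ell$.
    By Lemma~\ref{lem:one-copy}, each added copy reduces this count by at most one, so $\ell \ge n(a)$.
    We can always take $a = b$.
    If $u$ is promoted and $\ell < L$, we can take $a = 1-g(\rho)$.
    This proves (c).

    Finally, no neighbor of $u$ has quality less than $b$ in run $\ell$.
    If $\theta \ge \ell$, then run $\theta$ is the same run.
    Otherwise it has $\ell-\theta$ fewer copies, and by Lemma~\ref{lem:one-copy} each deletion pushes at most one vertex below quality $b$.
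    This proves (d).
\end{proof}

\subsection{Verifying the Inequality}
\label{sec:inequality}

\begin{proof}[Proof of Lemma~\ref{lem:inequality}]
    Multiply both sides by $c^2/b^2$.
    By Eqn.~\eqref{eqn:constants} and $c^2/b = e-2+b$, we must show that
    \[
        \psi(\sigma) = (1-2b)(e^\sigma - 1) + 1 - e^{-\sigma} - (e-2+b)\,\sigma
    \]
    is nonnegative on $[0,1]$.
    Using $be = 1$, we find $\psi(0) = \psi(1) = \psi'(1) = 0$.
    The second derivative $\psi''(\sigma) = (1-2b)e^\sigma - e^{-\sigma}$ is increasing, with $\psi''(0) = -2b < 0$ and $\psi''(1) = e-2-b > 0$.
    So there is a point $\sigma_0 \in (0,1)$ such that $\psi$ is concave on $[0,\sigma_0]$ and convex on $[\sigma_0,1]$.
    On $[\sigma_0,1]$, the function lies above its tangent at $1$, which is the zero function.
    On $[0,\sigma_0]$, it is concave and nonnegative at both ends.
\end{proof}

\section{Hardness}
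\label{sec:hardness}

This section proves Theorem~\ref{thm:hardness}.
The instance starts as the upper triangular graph of \citet{KVV90}, which \cite{MP12,AS24} also use for stochastic rewards.
We stop it early and give each remaining offline vertex its own online vertices.
An online vertex is \emph{private} to $u$ if $u$ is its only neighbor.

\paragraph{Instance.}
Let $m = \lceil 1/p \rceil$, $\delta = e^{-\lambda}$, and $k = \lfloor (1-\delta) n \rfloor$.
Label $n$ offline vertices $u_1, \dots, u_n$ in a hidden uniformly random order, and let $R_i = \{u_i, \dots, u_n\}$.
\begin{enumerate}
    \item In round $i = 1, \dots, k$, there arrive $m$ online vertices adjacent to all of $R_i$.
    \item Then each vertex of $R_{k+1}$ receives $m$ private online vertices.
\end{enumerate}
Assigning round $i$ to $u_i$, and each private vertex to its neighbor, gives every offline vertex $m \ge 1/p$ online vertices.
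Hence $\opt = n$.

\begin{proof}[Proof of Theorem~\ref{thm:hardness}]
    Fix any online algorithm.
    Let $Z_i$ be the number of successes in round $i$, so that $\E[Z_i] \le mp$.
    Let $Y_i$ be the number of successful vertices in $R_{i+1}$ at the end of round $i$, with $Y_0 = 0$.
    At that moment $R_i$ contains $Y_{i-1} + Z_i$ successful vertices.
    Conditioned on all that has happened, $u_i$ is a uniformly random member of $R_i$. Thus
    \[
        \frac{\E[Y_i]}{n-i} = \frac{\E[Y_{i-1}] + \E[Z_i]}{n-i+1} ~, \qquad \text{and so} \qquad \E[Y_k] = (n-k) \sum_{i=1}^k \frac{\E[Z_i]}{n-i+1} ~.
    \]
    In the second phase, each unsuccessful vertex of $R_{k+1}$ succeeds with probability at most $\gamma = 1-(1-p)^m$. Therefore
    \[
        \E[\alg] \le \sum_{i=1}^k \E[Z_i] + \gamma\big(n-k-\E[Y_k]\big)
        = \gamma(n-k) + \sum_{i=1}^k \E[Z_i] \Big(1 - \frac{\gamma(n-k)}{n-i+1}\Big) ~.
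    \]
    The coefficients of the $\E[Z_i]$ lie in $[0,1]$, and $\E[Z_i] \le 1+p$.
    As $n \to \infty$, we have $k/n \to 1-\delta$ and $\sum_{i=1}^k \frac{1}{n-i+1} \to \lambda$. Hence
    \[
        \limsup_{n \to \infty} \frac{\E[\alg]}{n} \le 1 - \delta + \gamma\delta(1-\lambda) + p(1-\delta) ~.
    \]
    For $p < 1$, the bound $(1-p)^{1/p-1} \ge 1/e$ and $m < 1/p+1$ give $(1-p)^m \ge (1-p)^2/e \ge b - p$.
    So $\gamma \le c + p$, which also holds for $p = 1$.
    By Eqn.~\eqref{eqn:constants}, the right side above is at most
    \[
        1 - \delta + b\delta + p\delta + p(1-\delta) = 1 - c\,\delta + p = \Gamma + p ~.
    \]
    For each $n$, some fixed labeling is no better for the algorithm than the average one.
\end{proof}

\section{Decomposable Probabilities}
\label{sec:decomposable}

This section proves Theorem~\ref{thm:decomposable}.
As in \citet{Udwani24}, we view the factor $r_v$ as the probability that $v$ is present at all.
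Our algorithm counts failed matches, so it must simulate this event.

\paragraph{Algorithm.}
Run Algorithm~\ref{alg:expiring} with the probabilities $p_u$, but let $j_u$ count only the matches of \emph{active} online vertices.
Whether $v$ is active is decided after it has been handled.
\begin{enumerate}
    \item If its match to $u$ succeeds, then $v$ is active.
    \item If its match to $u$ fails, then $v$ is active with probability $r_v(1-p_u)/(1-r_v p_u)$.
    \item If it has no unsuccessful neighbor, then $v$ is active with probability $r_v$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:decomposable}]
    Given any history, $v$ is active with probability $r_v$, and the match of an active $v$ to $u$ succeeds with probability $p_u$.
    An inactive vertex leaves the state of the algorithm unchanged.
    So the outcome has the same distribution as in the following experiment.
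    Keep each $v$ independently with probability $r_v$, and run Algorithm~\ref{alg:expiring} on the resulting instance with probabilities $p_u$.
    By Theorem~\ref{thm:algorithm}, $\E[\alg] \ge \Gamma \cdot \E[\opt']$, where $\opt'$ is the LP value of this random instance.

    Let $x$ be an optimal LP solution of the original instance, and let $X_u$ be the sum of $p_u x_{uv}$ over the neighbors $v$ of $u$ that are kept.
    Scaling the variables of each $u$ down if necessary shows that $\opt' \ge \sum_u w_u \min\{X_u,1\}$.
    The mean $\mu_u = \sum_v p_u r_v x_{uv}$ of $X_u$ is at most $1$, and its variance is at most $p\mu_u$. Thus
    \[
        \E|X_u - 1| \le \sqrt{(1-\mu_u)^2 + p\mu_u} \le 1 - \mu_u + \mu_u\sqrt{p} ~,
    \]
    where the last step follows by squaring, using $p \le 2\sqrt{p}$.
    Since $\min\{X_u,1\} = (X_u + 1 - |X_u-1|)/2$, we get $\E[\min\{X_u,1\}] \ge (1-\sqrt{p}/2)\,\mu_u$.
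    The theorem follows because $\sum_u w_u \mu_u = \opt$.
\end{proof}

\section{Ranking and Stochastic Balance}
\label{sec:suboptimal}

This section proves Theorem~\ref{thm:suboptimal}, by realizing the two scenarios described in Section~\ref{sec:contributions}.
Throughout, $p = 1/m$ for a large integer $m$, $q = 1-p$, and $\gamma = 1-q^m$.
We first let the instance grow with $m$ fixed, and then let $m \to \infty$, so that $\gamma \to c$.

\paragraph{Failure of Ranking.}
Take a pool of $n$ offline vertices, with $n$ even, and further offline vertices $u_1, \dots, u_{n/2}$.
In round $j = 1, \dots, n/2$, there arrive $m$ online vertices adjacent to $u_j$ and to the whole pool.
Then each pool vertex receives $m$ private online vertices.
Clearly $\opt = 3n/2$.

Let $F$ be the number of successful vertices $u_j$, and let $D$ be the number of pool vertices that succeed during the rounds.
Since $\E[F+D] \le n/2$,
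\[
    \E[\alg] = \E\big[F + D + \gamma(n-D)\big] \le \gamma n + (1-\gamma)\frac{n}{2} + \gamma\,\E[F] ~.
\]
To bound $\E[F]$, give each online vertex an independent coin that shows heads with probability $p$, and let its match succeed exactly on heads.
Let $T_j$ be the number of heads in the first $j$ rounds.
If $u_j$ succeeds, then round $j$ contains a head, and all pool vertices ranked before $u_j$ succeeded earlier.
In particular there are fewer than $T_j$ such pool vertices.
Their number is uniform on $\{0,\dots,n\}$ and independent of the coins. Hence
\[
    \Pr[u_j \text{ succeeds}] \le \frac{\E[T_j \cdot \mathbf{1}\{\text{round $j$ has a head}\}]}{n+1} = \frac{\gamma(j-1)+1}{n+1} ~.
\]
Summing gives $\E[F] \le \gamma n/8 + 1$.
In the limit, the ratio is at most $\frac23\big(c + \frac{b}{2} + \frac{c^2}{8}\big) = 0.5773\ldots < 0.578$.

\paragraph{Failure of Stochastic Balance.}
Let $m$ be a multiple of $20$, and let $h_1 = m/4$, $h_2 = m/2$ and $h_3 = 3m/5$.
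The instance keeps a shrinking set $R$, which initially contains all $n$ offline vertices.
In stage $h = 0, \dots, h_3-1$, there arrive $q^h|R|$ online vertices adjacent to all of $R$.
The stages are interleaved with the following steps, in which all sets are fixed in advance.
\begin{enumerate}
    \item After each stage $h < h_2$, remove $pq^h|R|$ vertices from $R$.
    Let $P$ be what remains of $R$ after stage $h_2-1$.
    \item Just before stage $h_1$, remove a further set $B$ from $R$.
    Each vertex of $B$ immediately receives $h_3-h_1 = 0.35\,m$ private online vertices.
    \item The online vertices of stages $h_2, \dots, h_3-1$ are also adjacent to all of $B$.
    We choose $|B| = |P|\,(q^{h_2}-q^{h_3})/0.65$, so that these stages have $0.65\,m|B|$ online vertices in total.
    \item At the end, each vertex of $P$ receives $m$ private online vertices.
\end{enumerate}
All sizes are rational multiples of $|P|$, so we can make them integers.
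Assign each stage $h < h_2$ to the vertices removed after it in step 1, the later stages to $B$, and the private vertices to their neighbors.
Every offline vertex can receive exactly $m$ online vertices in this way, so $\opt = n$.

We claim that, as $n \to \infty$, with probability tending to $1$, all but $o(n)$ vertices $u \in R$ have been matched exactly $\min\{\theta_u,h\}$ times after the first $h$ stages.
We argue by induction over the finitely many stages.
By the law of large numbers, $q^h|R| + o(n)$ vertices of $R$ have $\theta_u > h$.
The $o(n)$ exceptional vertices absorb only $o(n)$ arrivals before they have more than $h$ matches each.
In the stages adjacent to $B$, all but $o(n)$ unsuccessful vertices of $B$ already have $h_3 > h$ matches.
Stochastic Balance serves the vertices with the fewest matches first.
So, up to $o(n)$ exceptions, stage $h$ gives one match to each vertex of $R$ with $\theta_u > h$.
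This proves the claim.

The expected gain from a stage is at most $p$ times its length.
The claim determines the gain from the private vertices up to $o(n)$. Therefore
\[
    \E[\alg] \le \big(n - |P| - |B|\big) + |P|\,(q^{h_2}-q^{h_3}) + |B|\,(q^{h_1}-q^{h_3}) + |P|\,q^{h_3}\gamma + o(n) ~.
\]
Now let $m \to \infty$, and put $x_1 = 1-e^{-1/4}$, $x_2 = 1-e^{-1/2}$ and $x_3 = 1-e^{-3/5}$.
Then $q^{h_i} \to 1-x_i$ and $\prod_{h<h_i}(1-pq^h) \to e^{-x_i}$. Hence
\[
    \frac{|B|}{|P|} \to N = \frac{x_3-x_2}{0.65} = 0.08879\ldots ~, \qquad
    \frac{n}{|P|} \to M = e^{x_2} + N e^{x_1} = 1.59289\ldots
\]
In the limit, the ratio is at most
\[
    \frac{M - 1 - N + (x_3-x_2) + N(x_3-x_1) + c\,(1-x_3)}{M} = 0.58331\ldots < 0.5834 ~.
\]
This completes the proof of Theorem~\ref{thm:suboptimal}.

\end{document}
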